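\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}}
\newcommand{\bC}{\mathbb C}\newcommand{\bZ}{\mathbb Z}\newcommand{\bV}{\mathbb V}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}\newcommand{\fs}{\mathfrak s}
\newcommand{\sW}{\mathcal W}\newcommand{\sY}{\mathcal Y}\newcommand{\sZ}{\mathcal Z}
\newcommand{\sH}{\mathcal H}\newcommand{\sC}{\mathcal C}\newcommand{\sO}{\mathcal O}
\newcommand{\Whit}{\mathsf{Whit}}\newcommand{\KL}{\mathsf{KL}}
\newcommand{\Mod}{\text{--}\mathsf{mod}}
\newcommand{\gk}{\widehat{\fg}_\kappa}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\ind}{ind}
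\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Av}{Av}

\begin{document}
\title{The affine Skryabin theorem with coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Raskin's affine Skryabin theorem recovers modules over a principal $\sW$-algebra from Whittaker representations of the Kac-Moody algebra. We show that the Kac-Moody vertex algebra may be replaced by any vertex superalgebra $V$ whose Kac-Moody symmetry is locally finite along arcs: Drinfeld-Sokolov reduction identifies Whittaker $V$-modules with modules over the reduction of $V$. The nilpotent element and the level are arbitrary, the symmetry may be a Lie superalgebra, and $V$ need not be graded or finitely generated.

The main step is to prove that reduction is bijective on intertwining operators. Under a flatness hypothesis, satisfied by affine vertex superalgebras and chiral differential operators, the equivalence extends to derived categories.
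\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Drinfeld-Sokolov reduction applies to any vertex algebra $V$ with Kac-Moody symmetry. It produces a vertex algebra $\Psi(V)$, and it turns $V$-modules into $\Psi(V)$-modules. One would like to know whether all $\Psi(V)$-modules arise this way, and from which $V$-modules.

For the principal reduction of a universal affine vertex algebra, the answer is the affine Skryabin theorem of \cite{R}. This paper answers the question for general $V$.

\subsection{Some notation}
We work over $\bC$. Let $\fg$ be a finite-dimensional direct sum of an abelian Lie algebra and simple Lie superalgebras, with a non-degenerate even supersymmetric invariant form $(-|-)$. Reductive Lie algebras are examples. Fix a \emph{good pair} $(x,f)$ of even elements: $\fg=\bigoplus_{j\in\frac12\bZ}\fg_j$ is the sum of the eigenspaces of $\operatorname{ad}x$, we have $f\in\fg_{-1}$, and the centralizer $\fg^f$ lies in $\fg_{\le0}$. Every $\mathfrak{sl}_2$-triple gives such a pair. Put $\chi=-(f|-)$ and $\chi(at^p)=\chi(a)\delta_{p,-1}$.

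The level $\kappa$ is any even supersymmetric invariant form. Let $\gk$ be the corresponding central extension of $\fg[t^{\pm1}]$ and $\bV$ its vacuum vertex algebra. Let $\KL$ be the category of smooth $\gk$-modules on which $\fg[t]$ acts locally finitely and $t\fg[t]$ acts locally nilpotently.

\emph{Throughout, $V$ is a vertex superalgebra with a homomorphism $\bV\to V$ that makes it an object of $\KL$.} Examples are the quotients of $\bV$, chiral differential operators on a group, $\sW$-algebras with their residual Kac-Moody symmetry, and tensor products of these.

We write $\Psi(V)=H^0(V\otimes F,Q)$ for the reduction, where $F$ is the ghost system and $Q$ the BRST differential. It receives a map from $\sW=\Psi(\bV)$, which is freely generated by fields $w_i$ of conformal weights $\Delta_i\ge1$ \cite{KW}.

\subsection{Skryabin's theorem, finite and affine}
Skryabin's theorem \cite[Appendix]{Pre} identifies modules over a finite $\sW$-algebra with the $\fg$-modules on which a certain nilpotent subalgebra acts through a generalized character.

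In the affine case, no smooth module satisfies the analogous condition for the loop algebra of that subalgebra. For $\fg$ reductive and $f$ principal, Raskin approximated the loop group $N((t))$ by compact open subgroups. He proved that the Whittaker model of the DG category of $\gk$-modules, which is the colimit of the resulting equivariant categories, is the DG category of $\sW$-modules \cite[Thm.~5.1.1]{R}. Dhillon and Raskin \cite{DR} later described the terms of this colimit in terms of $\sW$.

\subsection{Which $V$-modules?}
We use a different approximation, modeled on the one of M\oe glin and Waldspurger \cite{MW} for $p$-adic groups. Let $n>0$ be rational and \emph{generic}, which excludes a discrete set of values (\S\ref{ss:deg}). Then $\chi$ is a character of
\[
\bigoplus_{p+(n+1)j>n/2}\fg_j\,t^p .
\]
Let $\Whit^n(V)$ be the abelian category of $V$-modules on which the operators $y-\chi(y)$, for $y$ in this subalgebra, act locally nilpotently. Let $\Psi(V)\Mod^n$ be the category of $\Psi(V)$-modules on which the operators
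\[
w_{i,(p)},\qquad p+1>(n+1)\Delta_i-n/2,
\]
act locally nilpotently. For small $n$, these are the modes that lower the energy.

Put $\Psi_n(M)=H^0(M\otimes F_n,Q)$, where $F_n$ is the ghost Fock module defined in \S\ref{ss:whit}. If $\fg$ is a Lie algebra, this is the usual reduction, up to a shift of degree and parity.

\subsection{}
Here is the main result.

\begin{thm*}[Affine Skryabin with coefficients, Thm.~\ref{t:main}]
For every $V$ and every generic $n$, reduction is an equivalence
\[
\Psi_n:\Whit^n(V)\xrightarrow{\ \simeq\ }\Psi(V)\Mod^n .
\]
Every $\Psi(V)$-module is an increasing union of submodules lying in these categories.
\end{thm*}

In particular, every simple $\Psi(V)$-module is the reduction of a simple $V$-module.

There is also a derived version, for those $V$ that are \emph{flat} in the sense of \S\ref{ss:flat}. These include the universal affine vertex algebra of any Lie superalgebra containing $\fg$, and chiral differential operators on a reductive group. They also include the tensor product of an arbitrary $V$ with a vacuum algebra of $\fg$.

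\begin{thm*}[Thm.~\ref{t:der}]
If $V$ is flat, then $\Psi_n$ extends to an equivalence between the full subcategories of $D^+(V\Mod)$ and $D^+(\Psi(V)\Mod)$ of complexes with cohomology in $\Whit^n(V)$ and in $\Psi(V)\Mod^n$, respectively.
\end{thm*}

For $V=\bV$, $\fg$ reductive and $f$ principal, the colimit over $n$ gives back Raskin's theorem (\S\ref{ss:raskin}). We do not know whether flatness can be omitted from the derived statement. Without it, we only compare $\Ext^0$ and $\Ext^1$.

\subsection{Why is this not formal?}
In the finite setting, coefficients come at no cost. The reduction of an algebra is by definition the endomorphism algebra of a Whittaker module, and Skryabin's theorem makes that module a projective generator.

In the affine setting, $\Psi(V)$ is built from the vacuum module, which is not Whittaker. Given a $\Psi(V)$-module, the case $V=\bV$ only provides a $\gk$-module $M$. We still have to construct the fields of $V$ on $M$ and prove the Jacobi identity for them. The first task is accomplished by the following result, which also underlies the second.

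\begin{thm*}[Thm.~\ref{t:fusion}]
For $X\in\KL$ and $M,N\in\Whit^n(\bV)$, reduction is a bijection from intertwiners $X\otimes M\to N((z))$ to intertwiners $\Psi(X)\otimes\Psi_n(M)\to\Psi_n(N)((z))$.
\end{thm*}

\subsection{Other work}
The finite analogue of the last theorem is the compatibility of Skryabin's equivalence with translation \cite{Go}. Intertwiners among three objects of $\KL$ at irrational level are treated in \cite{CDN,AL}. A factorizable form of Raskin's theorem at critical level appears in \cite{GLC}. For particular pairs of algebras, inverse Hamiltonian reduction constructs $V$-modules from $\Psi(V)$-modules; see \cite{Ad,BN,FFR}.

Our main tool is a filtration that degenerates $\gk$ to a Heisenberg algebra. It is a relative of the modified Kazhdan-Kostant filtration in \cite[Appendix~B]{R}, and the idea of splitting off a Weyl algebra near $\chi$ is Losev's \cite{Lo}. We also use a Laplacian in the manner of \cite{Ko}, and the decomposition of the BRST complex from \cite{dBT,KW}.

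\subsection{Structure of the paper}
The filtration is set up in \S\ref{s:fil}. In \S\ref{s:km} we use it to treat $V=\bV$ in the form needed later. Intertwiners are the subject of \S\ref{s:fusion}, and the main theorem is proved in \S\ref{s:main}. Derived categories are discussed in \S\ref{s:der} and applications in \S\ref{s:app}. Results of \cite{R} are used only in \S\ref{ss:raskin}.

\subsection{Conventions}
Everything is $\bZ/2$-graded, and $\pm$ denotes a Koszul sign. For a vertex superalgebra $A$, we write $A\Mod$ for the \emph{abelian} category of all weak modules. A set of operators acts \emph{locally nilpotently} if each vector is killed by all sufficiently long products of them.

For $A$-modules $X,M,N$, an \emph{intertwiner} is an even map $X\otimes M\to N((z))$, $y\otimes v\mapsto\sum_p y_{(p)}v\,z^{-p-1}$, that satisfies the Jacobi identity for $a\in A$ and $y\in X$. We impose no translation axiom. The space of intertwiners is $I_A(X,M;N)$. The Jacobi identity includes the formulas
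\begin{align}
[a_{(r)},y_{(p)}]&=\sum_{i\ge0}\tbinom ri\,(a_{(i)}y)_{(p+r-i)},\label{e:comm}\\
(a_{(r)}y)_{(p)}&=\sum_{i\ge0}(-1)^i\tbinom ri\big(a_{(r-i)}y_{(p+i)}\mp(-1)^ry_{(r+p-i)}a_{(i)}\big).\label{e:iter}
\end{align}

\section{Filtrations and the Drinfeld-Sokolov complex}\label{s:fil}

\subsection{The complex}
We recall the construction of \cite[\S1]{KW}. Put $\fn=\fg_{>0}$. The free-field algebra $F$ has charged generators $b_u$ ($u\in\fn$) and dual generators $c^u$, of reversed parity and cohomological degrees $-1$ and $1$. It also has neutral generators $\Phi_u$ ($u\in\fg_{1/2}$).

Let $C=\bV\otimes F$. Embed $\fg$ in $C$ by $a\mapsto(at^{-1}-\chi(a))1$, so that $a_{(p)}=at^p-\chi(at^p)$. Let $\fs\subset C$ be the span of $\fg$ and the ghost generators. For $s,s'\in\fs$ we have
\begin{equation}\label{e:br}
[s_{(p)},s'_{(q)}]=\Omega(s,s')\delta_{p+q,-1}+[s,s']_{(p+q)}+p\,\kappa(s,s')\delta_{p+q,0},
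\end{equation}
where the last two terms occur only for $s,s'\in\fg$. The form $\Omega$ equals $\chi([-,-])$ on $\fg$ and is non-degenerate on the ghosts, which are orthogonal to $\fg$. Its radical is $\fg^f$.

The algebra $C$ is graded by conformal weight. For $a,u\in\fg_j$ we have $\Delta(a)=\Delta(b_u)=1-j$ and $\Delta(c^u)=j$, and the neutral ghosts have weight $\frac12$. The differential is $Q=(q_2+q_3)_{(0)}$. Here $q_2=\sum\pm u\,c^u+\sum c^u\Phi_u$, the element $q_3$ is cubic in the charged ghosts, and both have weight $1$.

Fix a homogeneous complement $\fg'$ to $\fg^f$ in $\fg$. It contains $\fn$. Let $\fs'$ be the span of $\fg'$ and the ghosts. Fix homogeneous bases of $\fg^f$, of $\fg'$, and of the ghosts, the first being denoted $\{a_i\}$. A \emph{mode} is an operator $s_{(p)}$ with $s$ a basis vector.

\subsection{Degrees}\label{ss:deg}
Let $\nu=(n,\varepsilon)$ be a pair of rational numbers with $0\le\varepsilon<n/2$. We abbreviate $(n,0)$ to $n$; non-zero $\varepsilon$ is needed only in \S\ref{s:der}. Define
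\[
|s|=(n+1)\Delta(s)-\tfrac n2\quad(s\in\fs'),\qquad
|a_i|=(n+1)\Delta(a_i)-\tfrac n2+\varepsilon,\qquad
\deg s_{(p)}=|s|-p-1 .
\]
We always assume that $\nu$ is \emph{generic}, meaning that no mode has degree $0$. So each mode is \emph{positive} or \emph{negative}.

Let $d=\deg s_{(p)}+\deg s'_{(q)}$ in \eqref{e:br}. The first term is non-zero only if $\Delta(s)+\Delta(s')=1$, and then $d=0$. The second has degree at most $d-(\frac n2-\varepsilon)$. The third is non-zero only if $\Delta(s)+\Delta(s')=2$, and then $d\ge n$. Thus only the first term survives in the associated graded. We obtain a Heisenberg superalgebra, in which the modes of $\fg^f$ are central and the negative modes of $\fs'$ are dual to the positive ones.

Our filtrations $G_\bullet$ are increasing and exhaustive. They are indexed by a fixed cyclic subgroup of $\mathbb Q$ containing $\frac12,\frac n2,\varepsilon$. A filtration is \emph{bounded} if $G_d=0$ for $d\ll0$. A module is \emph{filtered} if each mode $y$ maps $G_d$ to $G_{d+\deg y}$. A \emph{filtered basis} is a basis whose members $v$ are given degrees $|v|$, so that those with $|v|\le d$ span $G_d$. Vectors with prescribed degrees generate a filtered submodule in the evident way, and their symbols generate its associated graded.

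A \emph{word} is a product of modes, and its degree is the sum of theirs. Choose a total order on modes refining the degree. A word is \emph{ordered} if its letters weakly decrease from left to right and no odd letter repeats. We write $u_+$ and $u_-$ for ordered words in positive and in negative modes.

\subsection{}\label{ss:delta}
Give $C$ the filtration generated by the vacuum in degree $0$. By \eqref{e:iter}, if $\alpha\in G_dC$, then $\alpha_{(p)}$ has degree at most $d-p-1$ on any filtered $C$-module. Now $q_2\in G_1C$ and $q_3\in G_{1-n/2}C$. Hence $Q$ preserves filtrations, and $\gr Q$ is the quadratic operator defined by $q_2$.

The bracket of $\gr Q$ with modes is given by a weight-preserving differential $\delta$ on $\fs$. It kills $\fg^f$, and on $\fs'$ it is a complex
\[
0\to\fn\to\fg'\oplus\fg_{1/2}\to\fn^*\to0 .
\]
\emph{This complex is exact.} Indeed, the first map $b_u\mapsto\pm u\pm\Phi_u$ is injective, where $\Phi_u=0$ on $\fg_{\ge1}$. Up to signs, the second map is its transpose for $\Omega$. Finally, $\Omega$ pairs $\fg'_j$ perfectly with $\fg'_{1-j}$, so the middle term has dimension $2\dim\fn$.

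\subsection{Whittaker modules}\label{ss:whit}
By \S\ref{ss:deg}, the negative modes of $\fg$ span a subalgebra $\fk_\nu\subset\gk$. Let $\Whit^\nu(V)$ be the category of $V$-modules on which it acts locally nilpotently, and put $\Whit^\nu=\Whit^\nu(\bV)$. For $\varepsilon=0$ this is the definition from the introduction.

\begin{lem}\label{l:nilp}
For a vector $v$ in a smooth $\gk$-module, the following are equivalent:
\begin{enumerate}
\item[(i)] $v$ is killed by all sufficiently long words in negative modes;
\item[(ii)] $u_-v=0$ for all but finitely many $u_-$;
\item[(iii)] $v$ is killed by all words of sufficiently negative degree.
\end{enumerate}
Such vectors form a submodule. The category $\Whit^\nu$ is closed under subquotients, sums and extensions.
\end{lem}

\begin{proof}
By smoothness, the letters of all the $u_-$ with $u_-v\neq0$ lie in one finite set. So (i) implies (ii). By \eqref{e:br}, a word is a combination of words $u_+u_-$ of no greater degree, so (ii) implies (iii). Clearly (iii) implies (i) and is preserved by modes.

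For an extension, we check (ii). The words of some fixed length in the finite set above send $v$ to finitely many vectors of the submodule, and long words kill these.
\end{proof}

So finitely many vectors of $M\in\Whit^\nu$ always generate a bounded filtration. Conversely, a module with a bounded filtration lies in $\Whit^\nu$.

Let $F_\nu$ be the Fock module for $F$ generated by a vector $1_\nu$ that is killed by the negative ghost modes. We place $1_\nu$ in degree $0$ and in cohomological degree $0$. For $M\in\Whit^\nu$, put $C(M)=M\otimes F_\nu$ and $\Psi_\nu(M)=H^0C(M)$. If $M$ is filtered, let $(\gr M)^{vac}$ be the space of \emph{vacuum vectors}, i.e., those killed by the negative modes of $\fg'$.

\begin{prop}\label{p:hodge}
Let $M\in\Whit^\nu$.
\begin{enumerate}
\item We have $H^iC(M)=0$ for $i\ne0$. The functor $\Psi_\nu$ is exact and faithful.
\item There is a space of cocycles $\sH(M)$ that maps isomorphically to $\Psi_\nu(M)$, with $\sH(M')=\sH(M)\cap C(M')$ for submodules $M'$.
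\item Suppose $M$ has a bounded filtration. Filter $\Psi_\nu(M)$ by the classes of cocycles in $G_dC(M)$. This agrees with the subspace filtration on $\sH(M)$, and
\[
\gr\sH(M)=(\gr M)^{vac}\otimes1_\nu .
\]
If the symbol of a cocycle lies in this space, then it is also the symbol of its class.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a weight-preserving contraction $h$ of $(\fs',\delta)$. Let $y$ run over the positive modes of $\fs'$, and let $y^*$ be the dual basis of the span of the negative ones. Put
\[
H=\sum_y h(y)\,y^*,\qquad L=[Q,H].
\]
The sum is finite on each vector. Both operators are functorial in $M$ and preserve any filtration.

Suppose $M$ has a bounded filtration. The algebraic Stone-von Neumann theorem gives
\[
\gr C(M)=\Sym(\text{positive modes of }\fs')\otimes(\gr M)^{vac}.
\]
Here $\gr Q$ and $\gr H$ are the derivations of the first factor that extend $\delta$ and $h$. So $\gr L$ is the Euler operator of that factor.

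Each $G_dC(M)$ has a finite filtration. Therefore $L$ is locally finite, and its decomposition into generalized eigenspaces lifts the eigenspace decomposition of $\gr L$. Let $\sH(M)$ be the generalized kernel. It lies in cohomological degree $0$. The other summands are acyclic, since on them $L$ is both invertible and null-homotopic. The projection to $\sH(M)$ is a filtered chain map, which gives (3). Also $\sH(M)\neq0$ if $M\ne0$.

A general $M$ is a directed union of modules that admit bounded filtrations, so (1) and (2) follow.
\end{proof}

\subsection{Standard modules}\label{ss:std}
Let $\fk$ be $\fg[t]$ or $\fk_\nu$. Let $E$ be a smooth $\fk$-module with a bounded filtration on which each mode $y\in\fk$ has degree \emph{strictly} less than $\deg y$. We call $M=\ind_\fk^{\gk}E$, with the filtration generated by $E$, a \emph{standard module of type $\fk$}. It is \emph{finite} if $\dim E<\infty$. By PBW, $\gr M$ is the Heisenberg module induced from the trivial action on $\gr E$.

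For modules of type $\fg[t]$ and for objects of $\KL$, we put $C(M)=M\otimes F$ and $\Psi(M)=H^0C(M)$. When the two types are discussed together, $\Psi$ stands for $\Psi$ or $\Psi_\nu$ accordingly.

\begin{prop}\label{p:std}
Let $M$ be standard. Then $H^iC(M)=0$ for $i\neq0$. Moreover, $\Psi(M)$ is identified with a space of cocycles whose subspace filtration is bounded and satisfies
\[
\gr\Psi(M)=\Sym(\text{modes of $\fg^f$ not in $\fk$})\otimes\gr E\ \subset\ \gr C(M).
\]
\end{prop}

\begin{proof}
For $\fk=\fk_\nu$, this is Proposition~\ref{p:hodge}. For $\fk=\fg[t]$, we use two facts from \cite[(2.4)--(2.6) and \S4]{KW}.
\begin{itemize}
\item The creation operators of the fields $b_u$ and $Qb_u=u+(\text{ghost terms})$ span an acyclic DG Lie superalgebra $\mathfrak c_+$.
\item There are fields $J^a=a+(\text{a term bilinear in }b,c)$ for $a\in\fg_{\le0}$. The brackets among the $J,c,\Phi$ are linear up to constants, and these fields generate a $Q$-stable subalgebra $C_-\subset C$.
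\end{itemize}
Let $C_-(M)$ be the $C_-$-submodule generated by $E$. It is $Q$-stable, since $Qe=\sum_{u,\,i\ge0}\pm c^u_{(-1-i)}(ut^i)e$. By PBW, multiplication $U(\mathfrak c_+)\otimes C_-(M)\to C(M)$ is an isomorphism of complexes. So $C_-(M)\subset C(M)$ is a quasi-isomorphism.

The symbol of $J^a$ is $a$, and the creation operators of $J,c,\Phi$ have positive degree. Hence the filtration on $C_-(M)$ is bounded. Its associated graded is $\gr E$ tensored with the symmetric algebra on the creation modes of the complex $\fg_{\le0}\oplus\fg_{1/2}\xrightarrow{\delta}\fn^*$. This map is surjective with kernel $\fg^f$. So the cohomology of $\gr C_-(M)$ is the stated space, in degree $0$, and we may take $\Psi(M)=Z^0C_-(M)$.
\end{proof}

\subsection{}\label{ss:pbw}
Taking $M=\bV$ and $\varepsilon=0$, we find $w_i\in\sW\subset C_-$ of weight $\Delta_i=\Delta(a_i)$ with symbol $a_i$. This means that each monomial of $w_i-a_i$ has at least two factors or contains a derivative. Therefore $w_i$ has symbol $a_i$ for \emph{every} $\nu$. We fix these elements, and give $w_{i,(p)}$ the degree and the place in the order of $a_{i,(p)}$. In Propositions~\ref{p:hodge} and \ref{p:std}, $w_{i,(p)}$ acts on $\gr\Psi(M)$ as $a_{i,(p)}$.

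Let $M=\ind E$ be standard. For $e$ in a filtered basis of $E$, let $\tilde e\in\Psi(M)$ be any element with symbol $e$. Then:
\begin{equation}\label{e:pbw}
\parbox{0.85\textwidth}{\emph{The ordered words in those $w_{i,(p)}$ with $a_{i,(p)}\notin\fk$, applied to the vectors $\tilde e$, form a filtered basis of $\Psi(M)$.}}
\end{equation}

\subsection{Weyl modules}
Give $\fg_jt^i$ the bidegree $(i,j)$, and let $E$ be a finite-dimensional $(\bZ\times\frac12\bZ)$-graded $\fg[t]$-module. For $e$ of bidegree $(i,j)$, put $\Delta(e)=-i-j$ and $|e|=(n+1)\Delta(e)$. For $a\in\fg_j$ and $r\ge0$, the operator $at^r$ has degree $-(n+1)(j+r)\le\deg a_{(r)}-\frac n2$ on $E$. So $X=\ind E$ is finite standard. We call it a \emph{Weyl module}. The module $\Psi(X)$ is graded by $\Delta$, and we take $\tilde e$ homogeneous of weight $\Delta(e)$.

\begin{lem}\label{l:kl}
\begin{enumerate}
\item Any finite subset of an object of $\KL$ lies in the image of $E$ under a map from a Weyl module $\ind E$. The same holds in $\Whit^\nu$ with finite standard modules of type $\fk_\nu$.
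\item For $X\in\KL$ and $i>0$, we have $H^iC(X)=0$. Hence $\Psi$ preserves surjections in $\KL$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $E_0$ be a finite-dimensional $\fg[t]$-submodule. As a $\fg$-module, it is graded by the generalized eigenvalues of $x$, which we translate into $\frac12\bZ$ one coset at a time. Take for $E$ the quotient of $\ind_\fg^{\fg[t]}E_0$ by its part of large $t$-degree.

In $\Whit^\nu$, a finite set lies in a finite-dimensional nilpotent $\fk_\nu$-module. Only finitely many modes act non-trivially on it. Filter it by a composition series with widely spaced jumps.

(2) Fix a small $\tau>0$. For this proof only, give the \emph{levels} $1-\tau j$, $1-\tau j$, $\tau j$, $\frac12$ to the fields $a,b_u,c^u,\Phi$, where $a,u\in\fg_j$. Thus $at^r$ has level $-r-\tau j$. The four levels are positive, and $Q$ does not raise the level.

We may assume $X$ is finitely generated. By (1), it then has a filtration by non-negative levels compatible with the action. Fix $h$. We show, for all such filtered $X$ at once, that a cocycle $\xi\in C^i(X)$ of level $\le h$ with $i>0$ is a coboundary. For $i$ large, independently of $X$, there are no non-zero cochains of level $\le h$. So we may use descending induction on $i$.

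Let $P=\ind_{\fg[t]}^{\gk}X$, and let $K$ be the kernel of the strictly filtered surjection $P\to X$. The $E_0$ in (1) inherits from $E$ a filtration making $\ind E_0$ standard. So $P$ is a union of standard modules, and $H^{>0}C(P)=0$. Lift $\xi$ to $\eta\in C^i(P)$ of level $\le h$. By induction, $Q\eta=Q\zeta$ with $\zeta\in C^i(K)$. Then $\eta-\zeta$ is a coboundary, and so is its image $\xi$.
\end{proof}

\section{The Kac-Moody case}\label{s:km}

\subsection{Reordering}
The brackets in $\sW$ are not linear, so we first need a substitute for PBW.

Let $X=\ind E$ be a Weyl module, possibly zero, and let $N$ be a $\sW$-module with an intertwiner in $I_\sW(\Psi(X),N;N)$. Consider words in the $w_{i,(p)}$ and the $\tilde e_{(p)}$, where $\deg\tilde e_{(p)}=|e|-p-1$. The \emph{charge} of a word is its number of letters $\tilde e_{(p)}$. For $\sW$-modules, $u_\pm$ denote ordered words in the positive and negative $w_{i,(p)}$.

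\begin{lem}\label{l:reorder}
On any given vector, a word acts as a finite combination of words $u_+\,m\,u_-$ of the same charge and no greater degree, where $m$ is a product of letters $\tilde e_{(p)}$.
\end{lem}

\begin{proof}
The \emph{height} of a word is the sum of the weights $\Delta_i$ or $\Delta(e)$ of its letters. For a given charge, heights are bounded below. By induction, it suffices to express $[w_{i,(r)},y_{(p)}]$, for $y=w_j$ or $\tilde e$, through words of the same charge and no greater degree whose height is smaller by at least $1$. This also disposes of squares of odd letters.

By \eqref{e:comm}, the bracket is a combination of the $(w_{i,(l)}y)_{(p+r-l)}$ with $l\ge0$. The vector $w_{i,(l)}y$ has weight $\Delta_i+\Delta(y)-l-1$ and degree at most $|a_i|+|y|-l-1$. Expand it in the homogeneous filtered basis \eqref{e:pbw}, and then apply \eqref{e:iter}. On a given vector, this yields finitely many words of the required degree, and their heights are at most that weight.
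\end{proof}

Let $\sW\Mod^\nu$ be the category of $\sW$-modules on which the negative $w_{i,(p)}$ act locally nilpotently. By the charge zero case, \emph{Lemma~\ref{l:nilp} holds for $\sW$}, with the same proof.

\subsection{}
\begin{thm}\label{t:km}
The functor $\Psi_\nu:\Whit^\nu\to\sW\Mod^\nu$ is an equivalence.
\end{thm}

\begin{proof}
By Proposition~\ref{p:hodge}, the functor lands in $\sW\Mod^\nu$ and is exact and faithful. It commutes with direct sums.

\step1 \emph{Every submodule of $\Psi_\nu(M)$ is the reduction of a submodule of $M$.}

It suffices to treat the submodule generated by one vector $\xi\in\sH(M)$. Write $\xi=\sum v_i\otimes\lambda_i$, where the $\lambda_i$ are distinct monomials in $F_\nu$ and $\lambda_0=1_\nu$. Let $M'$ be the filtered module generated by the $v_i$ in degrees $-\deg\lambda_i$. Its filtration is bounded, and $\xi\in G_0\sH(M')$.

By Proposition~\ref{p:hodge}, the symbol of $\xi$ lies in $(\gr M')^{vac}\otimes1_\nu$. So the symbols of the $v_i$ with $i\ne0$ vanish, and the symbol of $v_0$ is a vacuum vector that generates $\gr M'$. It therefore generates $(\gr M')^{vac}$ under the modes of $\fg^f$. Hence $\xi$ generates $\Psi_\nu(M')$ over $\sW$.

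\step2 \emph{The functor is full.}

The graph of a map $\Psi_\nu(M)\to\Psi_\nu(N)$ is the reduction of a submodule of $M\oplus N$. By exactness and faithfulness, this submodule projects isomorphically to $M$. So it is itself a graph.

\step3 \emph{The functor is essentially surjective.}

The essential image is closed under sums and, by Step 1, under subquotients. So consider a module $N'$ generated by one vector $\eta$. Choose $d\ge0$ such that all words of degree $<-d$ kill $\eta$.

Let $M=\ind\big(U(\fk_\nu)/G_{<-d}\big)$, filtered by placing its generator in degree $0$. Then $G_{<-d}M=0$. By PBW, $\gr M$ surjects onto the Heisenberg module
\[
\Sym(\text{positive modes of }\fg)\otimes\big(\Sym(\text{negative modes of }\fg^f)/G_{<-d}\big).
\]
Taking vacuum vectors is exact. So the generator of this quotient lifts to $(\gr_0M)^{vac}$, and then to some $\xi\in G_0\Psi_\nu(M)$. The vectors $u_+u_-\xi$ with $\deg u_-\ge-d$ are linearly independent, because the images of their symbols are.

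By Lemma~\ref{l:reorder}, the same words applied to $(\xi,\eta)$ span the submodule of $\Psi_\nu(M)\oplus N'$ that it generates. This submodule thus injects into $\Psi_\nu(M)$, and it surjects onto $N'$.
\end{proof}

\section{Compatibility with fusion}\label{s:fusion}

\subsection{}
Tensoring an intertwiner $\sY$ for $\bV$ with the action of $F$ on its Fock module gives an intertwiner for $C$. By \eqref{e:comm}, $Q$ is a derivation of it. So we obtain an intertwiner $\Psi(\sY)$ on cohomology. This section proves:

\begin{thm}\label{t:fusion}
For $X\in\KL$ and $M,N\in\Whit^\nu$, reduction is a bijection
\[
I_\bV(X,M;N)\to I_\sW\big(\Psi(X),\Psi_\nu(M);\Psi_\nu(N)\big).
\]
\end{thm}

\subsection{Fusion of standard modules}
Let $X=\ind E$ be standard of type $\fg[t]$, and let $M=\ind M^0$ be standard of either type $\fk$. Let $\gk$ act on $E[z^{\pm1}]$, with trivial action of the center, by
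\[
at^r\cdot ez^p=\sum_{i\ge0}\tbinom ri\,(at^ie)\,z^{p+r-i}.
\]

\begin{lem}\label{l:univ}
For a smooth module $N$, the rule $ez^p\otimes v\mapsto e_{(p)}v$ identifies $I_\bV(X,M;N)$ with the space of $\fk$-maps $E[z^{\pm1}]\otimes M^0\to N$ that kill each $ez^p\otimes v$ for $p\gg0$.
\end{lem}

\begin{proof}
By the tensor identity, such a map extends uniquely to a $\gk$-map $E[z^{\pm1}]\otimes M\to N$, and the vanishing property persists. This amounts to giving fields $e(z):M\to N((z))$ that satisfy \eqref{e:comm} for $a\in\fg$.

On $M\oplus N$, these fields and the currents are pairwise local. So they generate a vertex superalgebra of fields, for which $M\oplus N$ is a module \cite{Li}. The map $e\mapsto e(z)$ into this algebra is $\fg[t]$-linear. Its extension to $X$ is the desired intertwiner. Uniqueness follows from \eqref{e:iter}.
\end{proof}

Give $ez^p\otimes v$ the degree $|e|+|v|-p-1$. Since $at^i$ has degree $<\deg a_{(i)}$ on $E$, the operator $at^r$ has degree $<\deg a_{(r)}$ on $E[z^{\pm1}]$. So we get a standard module
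\[
X\boxtimes_dM=\ind_\fk^{\gk}\big((E[z^{\pm1}]\otimes M^0)/L_d\big),\qquad
L_d=\begin{cases}G_{<-d}&\text{if }\fk=\fk_\nu,\\ z^dE[z]\otimes M^0&\text{if }\fk=\fg[t].\end{cases}
\]
By the lemma, it receives a canonical intertwiner from $X\otimes M$. If $X$ and $M$ are finite, then every intertwiner factors through this one for $d\gg0$.

By \eqref{e:comm} and \eqref{e:iter}, the canonical intertwiner is filtered: $(G_aX)_{(p)}G_bM\subset G_{a+b-p-1}$. The same then holds for the complexes $C(-)$. If $\fk=\fg[t]$, these formulas also show that the subcomplexes $C_-(-)$ are respected. Thus $\tilde e_{(p)}\tilde v$ is a cocycle with symbol $ez^p\otimes v$, and:
\begin{equation}\label{e:gen}
\parbox{0.85\textwidth}{\emph{In \eqref{e:pbw} for $X\boxtimes_dM$, one may use as generators the vectors $\tilde e_{(p)}\tilde v$ with $ez^p\otimes v\notin L_d$.}}
\end{equation}

\subsection{}
On the side of $\sW$, we only need a spanning statement.

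\begin{lem}\label{l:span}
Let $X$ be a Weyl module, $M$ finite standard of type $\fk_\nu$, and $N'$ any $\sW$-module. For an intertwiner in $I_\sW(\Psi(X),\Psi_\nu(M);N')$, the submodule generated by its coefficients is spanned by the vectors $u_+\tilde e_{(p)}\tilde v$. This submodule lies in $\sW\Mod^\nu$.
\end{lem}

\begin{proof}
By \eqref{e:pbw} and \eqref{e:iter}, the submodule is spanned by words of charge one applied to the $\tilde v$. We show by induction on $|v|$ that each of these is a combination of the stated vectors, of no greater total degree.

By Lemma~\ref{l:reorder} for $\Psi_\nu(M)\oplus N'$, it suffices to consider $u_+\tilde e_{(p)}u_-\tilde v$ with $u_-$ non-empty. Then $u_-\tilde v$ has degree $<|v|$. So its expansion in the filtered basis \eqref{e:pbw} involves only generators $\tilde v'$ with $|v'|<|v|$, and induction applies.

There are finitely many $e$ and $v$, and $\tilde e_{(p)}\tilde v=0$ for $p\gg0$. So the filtration by total degree is bounded, which gives the last claim.
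\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:fusion}]
\step1 Suppose $X$ is a Weyl module and $M$ is finite standard.

An intertwiner $\sY$ corresponds to a map $\varphi:X\boxtimes_dM\to N$. If $\Psi(\sY)=0$, then $\Psi_\nu(\varphi)=0$ by \eqref{e:gen}, and so $\varphi=0$.

Conversely, let $\sZ$ be an intertwiner for $\sW$. Choose $d$ such that its coefficients $\tilde e_{(p)}\tilde v$ of degree $<-d$ vanish. Those of the canonical intertwiner vanish too, since $G_{<-d}C(X\boxtimes_dM)=0$. Apply Lemma~\ref{l:span} to the sum of the two intertwiners, which takes values in $\Psi_\nu(X\boxtimes_dM)\oplus\Psi_\nu(N)$. By \eqref{e:gen}, the non-zero spanning vectors project to a basis of the first summand. So the submodule they span is the graph of a map $\Psi_\nu(X\boxtimes_dM)\to\Psi_\nu(N)$. By Theorem~\ref{t:km}, this map is the reduction of some $\varphi$. The intertwiner defined by $\varphi$ reduces to $\sZ$.

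\step2 In general, choose presentations $X_1\to X_0\to X\to0$ and $M_1\to M_0\to M\to0$ by direct sums of modules as in Step 1. The theorem holds for each pair $(X_i,M_j)$, and injectivity for $(X,M)$ follows.

Given $\sZ$, its pullback to $(X_0,M_0)$ is the reduction of some $\sY_0$. The pullbacks of $\sY_0$ to $(X_1,M_0)$ and $(X_0,M_1)$ have zero reduction, so they vanish. Thus $\sY_0$ descends to $(X,M)$. The result reduces to $\sZ$, because $\Psi(X_0)\to\Psi(X)$ and $\Psi_\nu(M_0)\to\Psi_\nu(M)$ are surjective by Lemma~\ref{l:kl} and Proposition~\ref{p:hodge}.
\end{proof}

\subsection{Bounded intertwiners}
An intertwiner between filtered source modules is \emph{$d$-bounded} if $(G_a)_{(p)}G_b=0$ whenever $a+b-p-1<-d$. For finite standard modules, this is automatic for large $d$. For others it is a real condition, and it can be tested after reduction.

\begin{lem}\label{l:bdd}
Let $X=\ind E$ be standard of type $\fg[t]$ with $E$ locally finite. Let $M$ be standard of type $\fk_\nu$, let $N\in\Whit^\nu$, and let $\sY\in I_\bV(X,M;N)$. If $\Psi(\sY)$ is $d$-bounded, then so is $\sY$.
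\end{lem}

\begin{proof}
It suffices to show that $\sY$ factors through $X\boxtimes_dM$, i.e., that it kills $L_d$. For this, we may replace $E$ and $M^0$ by finite-dimensional submodules with the induced filtrations. Then $\sY$ comes from a map $\varphi:X\boxtimes_{d'}M\to N$ with $d'\ge d$.

The kernel $K$ of $X\boxtimes_{d'}M\to X\boxtimes_dM$ is the standard module $\ind(L_d/L_{d'})$. The cocycles $\tilde e_{(p)}\tilde v$ of degree $<-d$ lie in $C(K)$, and they generate $\Psi_\nu(K)$ by \eqref{e:pbw}. By hypothesis, $\Psi_\nu(\varphi)$ kills them. So $\varphi(K)=0$ by faithfulness.
\end{proof}

\section{Affine Skryabin theorem with coefficients}\label{s:main}

\subsection{}
Let $\Psi(V)\Mod^\nu$ be the category of $\Psi(V)$-modules whose restriction to $\sW$ lies in $\sW\Mod^\nu$. We now prove:

\begin{thm}\label{t:main}
\begin{enumerate}
\item The functor $\Psi_\nu:\Whit^\nu(V)\to\Psi(V)\Mod^\nu$ is an equivalence.
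\item In a module $N$ over $V$ or over $\Psi(V)$, the vectors satisfying the conditions of Lemma~\ref{l:nilp} form a submodule $\Gamma_\nu N$. Over $\Psi(V)$, the submodules $\Gamma_nN$ increase with $n$ and exhaust $N$.
\end{enumerate}
\end{thm}

\subsection{The Jacobi defect}
Let $M\in\Whit^\nu$ and $\sY\in I_\bV(V,M;M)$, and extend $\sY$ to the complexes as in \S\ref{s:fusion}. Let $Y$ be the state-field map of $C(V)$, and let $R=\bC[z^{\pm1},w^{\pm1},(z-w)^{-1}]$, graded by degree. For $\xi,\xi'\in C(V)$, $\eta\in C(M)$ and $\phi\in R$, put
\begin{align*}
T_1&=\Res_z\Res_w\ \phi\;\sY(\xi,z)\sY(\xi',w)\eta,\\
T_2&=\pm\Res_w\Res_z\ \phi\;\sY(\xi',w)\sY(\xi,z)\eta,\\
T_3&=\Res_w\Res_{z-w}\ \phi\;\sY\big(Y(\xi,z-w)\xi',w\big)\eta.
\end{align*}
Here $\phi$ is expanded in increasing powers of $w$, of $z$, and of $z-w$, respectively. Let $D(\xi,\xi',\eta;\phi)=T_1-T_2-T_3$. We regard $V$ and $M$ as the subspaces $V\otimes1$ and $M\otimes1_\nu$. The Jacobi identity for $V$ acting on $M$ says that $D$ vanishes on them.

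Let $s\in\fs$, and let $g$ be one of $t^r$, $(t-z)^r$, $(t-w)^r$ with $r\in\bZ$. For $\sigma\in\{z,w,0\}$, expand $g=\sum g_i(t-\sigma)^i$ at $t=\sigma$ and put $s[g]_\sigma=\sum g_is_{(i)}$. Define $s[g]_\infty$ likewise from the expansion $g=\sum g_it^i$ at infinity. Absorbing the coefficients $g_i\in R$ into $\phi$, we have the Ward identity
\begin{equation}\label{e:ward}
s[g]_\infty D(\xi,\xi',\eta;\phi)=D(s[g]_z\xi,\xi',\eta;\phi)\pm D(\xi,s[g]_w\xi',\eta;\phi)\pm D(\xi,\xi',s[g]_0\eta;\phi).
\end{equation}
In fact, each $T_k$ satisfies it. For a single intertwiner, the analogous formula is \eqref{e:comm} or \eqref{e:iter}. Each $T_k$ is a composite of two intertwiners for $C$. One expands $g$ in the same variable as $\phi$, and applies the formula first to the outer intertwiner and then to the inner one. Only finitely many powers of that variable contribute to the residue, so all sums are finite.

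\subsection{}
\begin{proof}[Proof of Theorem~\ref{t:main}]
\step1 \emph{Proof of (2).}

By Lemma~\ref{l:nilp}, $\Gamma_\nu N$ is a submodule over $\bV$, respectively $\sW$. In the first case, restrict the action of $V$ to a Weyl module $X\to V$ and a finite standard module $M\to\Gamma_\nu N$. It factors through $X\boxtimes_dM\in\Whit^\nu$, so it lands in $\Gamma_\nu N$. In the second case, Lemma~\ref{l:kl} and Theorem~\ref{t:km} show that the images of such $\Psi(X)$ and $\Psi_\nu(M)$ span $\Psi(V)$ and $\Gamma_\nu N$. Now apply Lemma~\ref{l:span}.

As $n$ grows, the set of negative $w_{i,(p)}$ shrinks, and its members have $p>n/2$. So for large $n$ they all kill any given vector.

\step2 \emph{Full faithfulness.}

A $\gk$-map $\varphi:M\to N$ between $V$-modules is $V$-linear if and only if the intertwiner $y\otimes v\mapsto\varphi(Y(y,z)v)-Y(y,z)\varphi(v)$ vanishes. By Theorem~\ref{t:fusion}, this holds if and only if $\Psi_\nu(\varphi)$ is $\Psi(V)$-linear. So the claim follows from Theorem~\ref{t:km}.

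\step3 \emph{Construction of the fields.}

Let $N'\in\Psi(V)\Mod^\nu$. By Theorem~\ref{t:km}, $N'=\Psi_\nu(M)$ as a $\sW$-module. By Theorem~\ref{t:fusion}, the action of $\Psi(V)$ is the reduction of a unique $\sY\in I_\bV(V,M;M)$. By the same theorem, the restriction of $\sY$ to $\bV$ is the given action. In particular, the vacuum acts as the identity.

It remains to prove the Jacobi identity. Fix a Weyl module $X=\ind E\to V$ and a finite standard module $M_1=\ind M^0\to M$, and pull $D$ back to them. By Lemma~\ref{l:kl}, it suffices to show that $D(e,e',v;\phi)=0$ for $e,e'\in E$ and $v\in M^0$. For homogeneous $\phi$, we give $D(\xi,\xi',\eta;\phi)$ the \emph{nominal degree} $|\xi|+|\xi'|+|\eta|-\deg\phi-2$.

\step4 \emph{In $N'$, all words of charge two and sufficiently negative degree kill the vectors $\tilde v$.}

By Lemma~\ref{l:reorder}, it suffices to consider $u_+\tilde e_{(p)}\tilde e'_{(q)}u_-\tilde v$. Only finitely many of the vectors $\eta=u_-\tilde v$ are non-zero. So we need that $\tilde e_{(p)}\tilde e'_{(q)}\eta=0$ for $p+q\gg0$.

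This is clear if $q$ is large. Otherwise $p$ is large, and $\tilde e_{(p)}\eta=0$. Since $N'$ is a $\Psi(V)$-module, our vector then equals the finite sum $\sum_l\binom pl(\tilde e_{(l)}\tilde e')_{(p+q-l)}\eta$. This vanishes for $p+q\gg0$.

\step5 \emph{The vectors $D(e,e',v;\phi)$ vanish in sufficiently negative nominal degree.}

For large $d$, the restriction of $\sY$ to $X\otimes M_1$ factors through $M_2=X\boxtimes_dM_1$. Likewise, the restriction of the product of $V$ to $X\otimes X$ factors through $X_2=X\boxtimes_dX$. The canonical intertwiners are filtered. So it suffices to show that the pullbacks of $\sY$ to $X\otimes M_2$ (for $T_1$ and $T_2$) and to $X_2\otimes M_1$ (for $T_3$) are bounded.

By Lemma~\ref{l:bdd}, we may check this after reduction. Use the filtered bases of $\Psi_\nu(M_2)$ and $\Psi(X_2)$ given by \eqref{e:gen}, and expand by \eqref{e:iter} in the $\Psi(V)$-module $N'$. In both cases, a coefficient of degree $c$ becomes a combination of words of charge two applied to the $\tilde v$, of total degree at most $c$. Now Step 4 applies.

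\step6 \emph{The defect is a filtered operation.}

Let $N\subset M$ be the filtered $\gk$-module generated by the $D(e,e',v;\phi)$ in their nominal degrees. By \eqref{e:ward} with $g=t^r$, the span of these generators is stable under $\fk_\nu$, and each negative mode $y$ acts on it with degree $<\deg y$. By Step 5, $N$ is therefore a filtered quotient of a standard module. In particular, its filtration is bounded, and the symbols of the generators are vacuum vectors.

We claim that for all $\xi,\xi'\in C(X)$ and $\eta\in C(M_1)$, the vector $D(\xi,\xi',\eta;\phi)$ lies in $G_cC(N)$, where $c$ is its nominal degree. We may take the arguments to be PBW monomials. Note that \eqref{e:ward} is homogeneous for the nominal degree.

If $\xi,\xi'\in E$, we induct on the length of $\eta$, using $g=t^r$. The terms at $z$ and $w$ involve only modes $s_{(i)}$ with $i\ge0$, and these preserve $E$. In general, we induct on the total length of $\xi$ and $\xi'$, with $\eta$ arbitrary. A leading creation mode $s_{(r)}$ of $\xi$ is removed using $g=(t-z)^r$. The term at $w$ again involves only modes $s_{(i)}$ with $i\ge0$, and these do not lengthen $\xi'$. The case of $\xi'$ is symmetric. This proves the claim.

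\step7 \emph{Conclusion.}

By Step 6, $D(\tilde e,\tilde e',\tilde v;\phi)$ is a cocycle in $C(N)$ with the same symbol as $D(e,e',v;\phi)$. Its class in $\Psi_\nu(N)\subset N'$ is a Jacobi defect for the action of $\Psi(V)$ on $N'$, so it is zero. By Proposition~\ref{p:hodge}(3), the symbol of $D(e,e',v;\phi)$ is zero. These symbols generate $\gr N$, so $\gr N=0$. Since the filtration is bounded, $N=0$.
\end{proof}

\section{Derived categories}\label{s:der}

\subsection{Flatness}\label{ss:flat}
We call $V$ \emph{flat} if $H^i(\fk_\nu,J)=0$ for all $i>0$, all $\nu$, and all injective $J\in V\Mod$. Cohomology here is continuous: its cochains vanish on modes of sufficiently negative degree. So it commutes with directed unions of smooth modules.

\begin{thm}\label{t:der}
Let $V$ be flat. Then $D^+(\Whit^n(V))$ embeds fully faithfully in $D^+(V\Mod)$ and, through $\Psi_n$, in $D^+(\Psi(V)\Mod)$. The images consist of the complexes with cohomology in $\Whit^n(V)$ and in $\Psi(V)\Mod^n$, respectively. In particular, for $M,N\in\Whit^n(V)$ and all $i$,
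\[
\Ext^i_V(M,N)\simeq\Ext^i_{\Psi(V)}\big(\Psi_n(M),\Psi_n(N)\big).
\]
\end{thm}

Before the proof, we supply examples.

\begin{prop}\label{p:flat}
The algebra $V$ is flat in each of the following cases.
\begin{enumerate}
\item $V$ is the universal affine vertex algebra of a finite-dimensional Lie superalgebra $\fh\supset\fg$, at a level extending $\kappa$.
\item $V$ has a $\fg[t]$-stable vertex subalgebra $A$ such that $\ind_{\fg[t]}^{\gk}A\to V$ is bijective.
\end{enumerate}
\end{prop}

Case (2) includes chiral differential operators, with $A$ the functions on the arc group. It also includes the tensor product of a vacuum algebra of $\fg$ with any vertex superalgebra $A$ satisfying our standing assumption, with the diagonal currents.

\begin{proof}
(1) Let $\fh_\mu$ be the generalized eigenspaces of $x$. For $r>n$, let $L$ be the span of the $\fh_\mu t^p$ with $p+(n+1)\operatorname{Re}\mu>r$. This is a subalgebra normalized by $\fk_\nu$. The functor $J\mapsto J^L$, with values in $\fk_\nu/(\fk_\nu\cap L)$-modules, has an exact left adjoint, namely induction from $\fk_\nu+L$. So if $J$ is injective, then so is $J^L$, and it has no higher cohomology. The cochain complex of $J$ is the union over $r$ of those of the $J^L$.

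(2) Here a $V$-module is the same as an $A$-module with a smooth $\gk$-action satisfying \eqref{e:comm}. Indeed, as in Lemma~\ref{l:univ}, such data give a $\gk$-map from $V$ to a vertex algebra of fields. By \eqref{e:comm} it also respects products with elements of $A$, so it is a homomorphism.

Consider the $\fk_\nu$-stable subspaces $L\subset A[z^{\pm1}]$ that contain $\alpha z^p$ for each $\alpha\in A$ and $p\gg0$. For a vector $v$ in a $V$-module $J$, the annihilator of $U(\fk_\nu)v$ is such a subspace. This is because $\fk_\nu$ lowers degrees on $E[z^{\pm1}]$ for finite-dimensional $E\subset A$. So $J$ is the directed union of the $\fk_\nu$-modules $J^L$.

Let $A_L$ be the universal $A$-module generated by a vector killed by $L$. The loop algebra acts on the modes of $A$ by derivations, and it preserves the span of the Jacobi relations by \eqref{e:ward}. Hence $\fk_\nu$ acts smoothly on $A_L$, and $\ind_{\fk_\nu}^{\gk}(A_L\otimes B)$ is a $V$-module for every smooth $\fk_\nu$-module $B$. This functor of $B$ is exact and left adjoint to $J\mapsto J^L$. So for injective $J$, each $J^L$ is an injective smooth $\fk_\nu$-module, and has no higher cohomology.
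\end{proof}

\subsection{}\label{ss:derproof}
\begin{proof}[Proof of Theorem~\ref{t:der}]
On either side, $\Gamma_\nu$ is right adjoint to an exact inclusion, so it preserves injectives. It suffices to prove that $R^i\Gamma_n(N)=0$ for $i>0$ whenever $\Gamma_nN=N$. This gives full faithfulness, and the description of the images follows by truncation.

\step1 \emph{The vanishing holds for $V$-modules, for every $\nu$.}

Let $\sO=\bigcup_d(U(\fk_\nu)/G_{<-d})^*$, the functions on the prounipotent supergroup of $\fk_\nu$. The functors $H^i(\fk_\nu,\sO\otimes-)$ form a $\delta$-functor whose zeroth term is $\Gamma_\nu$. Its higher terms vanish on injective $V$-modules, by flatness and because $\sO$ is a union of iterated extensions of trivial modules. So these terms are the $R^i\Gamma_\nu$.

Any $N\in\Whit^\nu(V)$ is also a union of iterated extensions of trivial $\fk_\nu$-modules. So the claim follows from $H^{>0}(\fk_\nu,\sO)=0$, which is the Poincar\'e lemma.

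\step2 \emph{For $n<m$, the functor $D^+(\Psi(V)\Mod^n)\to D^+(\Psi(V)\Mod^m)$ is fully faithful.}

We may assume that exactly one non-generic value $n_0$ lies between $n$ and $m$. Our categories and functors depend only on the signs of the degrees of the modes. The degrees of the modes of $\fg^f$ increase with $n$. So choose $\varepsilon>0$ small, and then move $n$ close to $n_0$. For $\nu=(n,\varepsilon)$, the modes of $\fs'$ have the same signs as for $n$, and the modes of $\fg^f$ have the same signs as for $m$.

It follows that $\fk_\nu\subset\fk_n$, that $F_\nu=F_n$, and that $\Psi(V)\Mod^\nu=\Psi(V)\Mod^m$. By Theorem~\ref{t:main}, our functor is identified with the one induced by the inclusion $\Whit^n(V)\subset\Whit^\nu(V)$. By Step 1, both of these derived categories embed fully faithfully in $D^+(V\Mod)$.

\step3 \emph{The vanishing holds for $\Psi(V)$-modules.}

Let $N\in\Psi(V)\Mod^n$, and let $J^\bullet$ be an injective resolution of it in $\Psi(V)\Mod$. We show by induction on $i>0$ that $H^i(\Gamma_mJ^\bullet)=0$ for all $m\ge n$.

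Let $m'>m$. The complex $\Gamma_mJ^\bullet$ is obtained from $\Gamma_{m'}J^\bullet$ by applying the derived functor of $\Gamma_m$ on $\Psi(V)\Mod^{m'}$. By Step 2, that functor fixes $N$. By induction, the cone of $N\to\Gamma_{m'}J^\bullet$ has cohomology only in degrees $\ge i$. Hence
\[
H^i(\Gamma_mJ^\bullet)=\Gamma_mH^i(\Gamma_{m'}J^\bullet)\subset H^i(\Gamma_{m'}J^\bullet).
\]
By Theorem~\ref{t:main}(2), the colimit of the right side over $m'$ is $H^i(J^\bullet)=0$.
\end{proof}

\section{Applications}\label{s:app}

\subsection{Lifting modules}
The following is immediate from Theorem~\ref{t:main}.

\begin{cor}
Let $N$ be a finitely generated $\Psi(V)$-module. For all large generic $n$, there is a module $M\in\Whit^n(V)$, unique up to isomorphism, with $\Psi_n(M)\simeq N$. The lattices of submodules of $M$ and $N$ are isomorphic. In particular, $M$ is simple if and only if $N$ is.
\end{cor}

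\subsection{When is the reduction non-zero?}
\begin{cor}
Fix any generic $n$. Then $\Psi(V)\neq0$ if and only if some $V$-module contains a non-zero vector killed by $\fk_n$.
\end{cor}

\begin{proof}
By Theorem~\ref{t:main}(2), such a vector exists if and only if $\Whit^n(V)\ne0$. The vacuum of $\Psi(V)$ is killed by the negative $w_{i,(p)}$, so $\Psi(V)$ itself lies in $\Psi(V)\Mod^n$. Now apply Theorem~\ref{t:main}(1).
\end{proof}

Suppose that $\fg$ is a simple Lie algebra, that $(x,f)$ comes from an $\mathfrak{sl}_2$-triple, and that $V$ is a graded quotient of $\bV$. Arakawa \cite{Ar} proved that $\Psi(V)\ne0$ exactly when $f$ lies in the associated variety of $V$. So the nilpotent points of that variety are detected by eigenvectors in $V$-modules. This parallels the description of wave front sets in \cite{MW}.

\subsection{The Whittaker model}\label{ss:raskin}
Finally, let $V=\bV$, let $\fg$ be reductive, and let $f$ be principal. We explain how to recover \cite[Thm.~5.1.1]{R}.

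Let $\sC$ be the renormalized DG category of $\gk$-modules used there. Let $\sC_\nu\subset\sC$ be the $\chi$-twisted invariants for the prounipotent group $K_\nu$ corresponding to $\fk_\nu$. This category is compactly generated by $P_\nu=\ind_{\fk_\nu}^{\gk}\bC$. By Step 1 of \S\ref{ss:derproof}, its bounded part is $D^b(\Whit^\nu)$.

The group $K_n$ is the product of its intersections with $N((t))$ and with the opposite Borel loop group. As $n$ grows, the former increase to $N((t))$ and the latter decrease to the identity. These are the properties used in the proof of \cite[Lemma~2.9.1]{R}. That proof gives $\Whit(\sC)=\operatorname{colim}_n\sC_n$ under the functors $\Av_*$, where we take one $n$ from each interval of generic values.

The functor $\Av_*:\sC_n\to\sC_m$ has finite amplitude \cite[Lemma~B.4.1]{R}, and $\Av_*M\to M$ is an isomorphism on Drinfeld-Sokolov cohomology \cite[\S5.5]{R}. By Proposition~\ref{p:hodge} and Theorem~\ref{t:km}, the functor is therefore $t$-exact up to a shift, and on hearts it is the inclusion $\sW\Mod^n\subset\sW\Mod^m$. This determines it on bounded derived $\infty$-categories.

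It also preserves compact objects. Indeed, for consecutive $n<m$ and $\nu$ as in Step 2 of \S\ref{ss:derproof}, the compact object $P_n$ of $\sC_\nu$ lies in the thick subcategory generated by $P_\nu$. Moreover $\Psi_\nu(P_\nu)\simeq\Psi_m(P_m)$: by \eqref{e:pbw} and Lemma~\ref{l:reorder}, each is the universal module on a vector killed by the same set of $w_{i,(p)}$.

By Theorem~\ref{t:der}, $\Whit(\sC)$ is thus the ind-completion of the thick subcategory of $D^+(\sW\Mod)$ generated by the $\Psi_n(P_n)$. By \cite[Thm.~2.7.1]{R}, the generalized vacuum modules of \cite{R} are the reductions of another set of compact generators. So this ind-completion is the DG category of $\sW$-modules defined there.

\end{document}
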